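\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}{Fact}
\newcommand{\T}{\mathbb{T}^2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\Leb}{\mathrm{Leb}}

\title{A $C^{1+\alpha}$ connecting lemma for area-preserving maps\\ and the growth of rotation sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a connecting lemma for pseudo-orbits of area-preserving diffeomorphisms of closed surfaces in the $C^{1+\alpha}$ topology, where $\alpha>0$ is an absolute constant. The perturbations are Hamiltonian, and they keep control of a Birkhoff average or of a rotation vector.

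It follows that a $C^{1+\alpha}$-generic area-preserving diffeomorphism is transitive, and that each of its ergodic measures is a limit of periodic orbits. On the torus, a generic map homotopic to the identity has a rotation set with interior, and one of two things happens. Either this set is a rational polygon which is locally constant and which not even $C^0$-small perturbations can enlarge, or arbitrarily $C^{1+\alpha}$-small perturbations create periodic orbits with rotation vectors outside it.
\end{abstract}

\section{Introduction}

\subsection{General overview}

In \cite{AZ18}, Addas-Zanata considered a generic family of area-preserving diffeomorphisms of the torus at a parameter where the rotation set starts to grow, and showed that homoclinic tangencies must appear. Growth is the hypothesis of that theorem. Here we study the question which comes before it: when can a rotation set be made to grow?

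For homeomorphisms, the rotation set can be enlarged exactly when arbitrarily fine pseudo-orbits have rotation vectors outside it, and this is always the case unless it is a rational polygon \cite{AZ04,GK}. For diffeomorphisms, one has to turn such pseudo-orbits into orbits by a perturbation which is small together with its derivative. The general tools for doing so belong to the $C^1$ topology. On the other hand, the description of rotation sets by invariant manifolds \cite{AZ15a,AZ15b,AZ18} rests on Pesin theory, which needs a H\"older derivative.

We prove a connecting lemma in a topology where Pesin theory is available. It holds on every closed oriented surface. Besides its consequences for rotation sets, it takes two basic theorems on generic area-preserving maps beyond $C^1$: the transitivity theorem of Bonatti and Crovisier, and Ma\~n\'e's approximation of ergodic measures by periodic orbits.

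The idea is as follows. A pseudo-orbit with jumps of size $\delta$ can be realized by a $C^{1+\alpha}$-small perturbation if every ball of radius $\delta^{1-\gamma}$ contains a bounded number of its points, for some fixed $\gamma>0$. We choose a pseudo-orbit which nearly minimizes a certain cost. If it passed many times through such a ball, we could usually make a shortcut and lower the cost. This fails only when the linearized dynamics cannot move the point cheaply in some direction. By preservation of area, there is then a tangent vector which shrinks both in the past and in the future. In other words, the pseudo-orbit is going through an approximate tangency. It can slide a long way along this tangency at almost no cost, and random slides separate the remaining passages.

\subsection{Notation and definitions}

\begin{enumerate}
\item $S$ is a closed connected surface with an area form $\omega$ and a Riemannian metric inducing $\omega$. Area-preserving means preserving $\omega$, and smooth means $C^\infty$.

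\item $\DD^\infty$ denotes either the set of all smooth area-preserving diffeomorphisms of $S$, or one Hamiltonian isotopy class of them. Its closure in the $C^{1+\alpha}$ topology is denoted $\DD$. This is a Baire space with a countable base. A property is \emph{generic} if it holds on a residual subset of $\DD$.

\item A \emph{$\delta$-chain} for $g$ is a sequence $x_0,\dots,x_L$, $L\ge1$, whose \emph{jumps} $d(g(x_{k-1}),x_k)$ are at most $\delta$. If $x_L=x_0$ it is a \emph{$\delta$-cycle}. Cycles are extended periodically, and their terms are counted modulo $L$.

\item Let $g$ be a homeomorphism of $\T=\R^2/\Z^2$ homotopic to the identity, with a lift $\widetilde g$. The \emph{rotation set} $\rho(\widetilde g)$ consists of the limits of the sequences $(\widetilde g^{\,n_i}(z_i)-z_i)/n_i$ with $n_i\to\infty$. If $g$ preserves area, we put $\rho_\Leb(\widetilde g)=\int_{\T}(\widetilde g-\mathrm{id})\,d\Leb$. Nearby maps are always given nearby lifts.

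\item For small $\delta$, a $\delta$-cycle of length $L$ lifts to a chain from $\widetilde x_0$ to $\widetilde x_0+w$, with $w\in\Z^2$. Its \emph{rotation vector} is $w/L$. The closed convex hull of these vectors is denoted $\rho_\delta(\widetilde g)$.
\end{enumerate}

\subsection{Background and the main theorems}

\subsubsection{Closing and connecting lemmas}

In the $C^1$ topology one has the closing lemma of Pugh and Pugh--Robinson \cite{Pu,PR}, the ergodic closing lemma of Ma\~n\'e \cite{Ma} and the connecting lemma of Hayashi \cite{Ha}. The connecting lemma for pseudo-orbits, and with it generic transitivity in the conservative setting, is due to Bonatti--Crovisier and Arnaud--Bonatti--Crovisier \cite{BC,ABC}.

For area-preserving surface maps, periodic points are dense even $C^\infty$-generically \cite{AI,CPZ,EH}. These Floer-theoretic results do not join two given open sets, and no $C^\infty$ result can do so in general, because of the invariant curves of KAM theory \cite{Mo}. For twist maps close to integrable ones, invariant curves can be destroyed in intermediate topologies \cite{He}. For general area-preserving surface maps, I know of no earlier connecting lemma for pseudo-orbits, or ergodic closing lemma, in a topology finer than $C^1$.

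\subsubsection{Some facts about rotation sets}

All maps in this subsection are homotopic to the identity of $\T$.

\medskip\noindent{\bf Theorem A} \cite{MZ}. {\it The set $\rho(\widetilde g)$ is compact and convex, and it depends upper semicontinuously on $\widetilde g$ in the $C^0$ topology. It is the set of mean rotation vectors of the invariant probabilities, and its extreme points come from ergodic ones.}
\medskip

Applying recurrence to these ergodic measures, we get
\begin{equation}\label{pseudo}
\rho(\widetilde h)\subset\rho_\delta(\widetilde g)\quad\text{whenever } d_{C^0}(\widetilde h,\widetilde g)\le\delta/2 .
\end{equation}

\noindent{\bf Theorem B} \cite{AZ04,GK}. {\it If $\rho(\widetilde h)\subset\rho(\widetilde g)$ for all homeomorphisms $h$ in a $C^0$-neighborhood of $g$, then $\rho(\widetilde g)$ is the convex hull of finitely many rational points.}

\medskip\noindent{\bf Theorem C} \cite{AZ15a,AZ15b}. {\it Let $g$ be an area-preserving $C^{1+\alpha}$ diffeomorphism such that $\rho(\widetilde g)$ has interior. Then $\rho_\Leb(\widetilde g)$ is an interior point. If $g$ is transitive and $(0,0)$ is an interior point, then $\widetilde g$ is topologically mixing on $\R^2$.}
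\medskip

The rotation set of a $C^0$-generic homeomorphism is a locally constant rational polygon \cite{Pa,GK}. For diffeomorphisms, the closest earlier result is due to Guih\'eneuf \cite{Gu}: if $\rho(\widetilde g)$ has an extreme point which is not rational, then a $C^1$-small perturbation creates new rotation vectors.

\subsubsection{Statement of the main theorems}

\begin{theorem}[Connecting lemma]\label{main}
There is an absolute constant $\alpha>0$ with the following property. Let $f$ be a smooth area-preserving diffeomorphism of $S$, and let $\UU$ be a small $C^{1+\alpha}$-neighborhood of $f$. Call a \emph{perturbation} any element of $\UU$ of the form $\varphi\circ f$, with $\varphi$ smooth and Hamiltonian.
\begin{itemize}
\item[(a)] Given nonempty open sets $U,V\subset S$, some perturbation $h$ satisfies $h^k(U)\cap V\neq\emptyset$ for some $k\ge1$.
\item[(b)] Let $\psi:S\to\R$ be Lipschitz and $\epsilon>0$. If every perturbation has an invariant probability $\mu$ with $\int\psi\,d\mu>\epsilon$, then some perturbation has a periodic orbit on which the average of $\psi$ is positive.
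\item[(c)] Let $S=\T$, let $f$ be homotopic to the identity, and let $\Omega\subset\R^2$ be closed and convex. If $\rho_\delta(\widetilde g)\not\subset\Omega$ for every perturbation $g$ and every $\delta>0$, then some perturbation has a periodic orbit with rotation vector outside $\Omega$.
\end{itemize}
\end{theorem}

The next two theorems hold for this $\alpha$, and for every smaller one.

\begin{theorem}\label{generic}
A generic $f\in\DD$ is transitive, and each of its ergodic measures is a weak$^*$ limit of measures equidistributed on periodic orbits of $f$.
\end{theorem}

\begin{theorem}\label{rotation}
Let $S=\T$. For a generic $f\in\DD$ homotopic to the identity, $\rho_\Leb(\widetilde f)$ is an interior point of $\rho(\widetilde f)$, and exactly one of the following holds.
\begin{itemize}
\item[(i)] \emph{Locking.} The set $\rho(\widetilde f)$ is a polygon with rational vertices, and the rotation set is constant on a neighborhood of $f$ in $\DD$. Moreover $\rho(\widetilde h)\subset\rho(\widetilde f)$ for every homeomorphism $h$ which is $C^0$-close to $f$.
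\item[(ii)] \emph{Growth.} The map $f$ is a $C^{1+\alpha}$-limit of elements of $\DD^\infty$ which have a periodic orbit with rotation vector outside $\rho(\widetilde f)$.
\end{itemize}
\end{theorem}

\noindent{\bf Remarks:}
\begin{itemize}
\item By Theorem \ref{rotation}, a rotation set which is constant on a nonempty open subset of $\DD$ is a rational polygon with interior. So mode locking never happens at any other shape.

\item Let $\DD^\infty$ be the Hamiltonian group of $\T$. By Theorems \ref{generic}, \ref{rotation} and C, the lift with $\rho_\Leb=(0,0)$ of a generic $f\in\DD$ is topologically mixing on the whole plane.

\item Some restriction on the topology is necessary. Hamiltonian maps $C^\infty$-close to $(x,y)\mapsto(x+\sin2\pi y,y)$ have essential invariant curves \cite{Mo}. They are not transitive, and their rotation sets are segments.

\item The value of $\alpha$ given by the proof is very small, and I have not tried to optimize it. I do not prove that case (i) of Theorem \ref{rotation} is dense.

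\item Some ingredients have earlier forms. Shortcuts go back to \cite{Ha}, and the separate treatment of short periodic orbits to \cite{BC,ABC}. Cutting a cycle in two and keeping the better half is done in \cite{AC,Gu}. Step 1 is in the spirit of the quantitative Kupka--Smale theorems of \cite{Yo,KH}. Its bounds are polynomial because it only concerns orbits with polynomially bounded derivatives.
\end{itemize}

Section 2 proves Theorem \ref{main}, and Section 3 deduces the other two.

\section{Proof of the connecting lemma}

There are five steps. All scales are powers of one large parameter $\nu\in\mathbb N$:
$$K=\nu^{400},\qquad N=K^{20},\qquad \delta=N^{-B}.$$
The letter $c$ denotes positive absolute constants which do not depend on $B$ and may change from line to line. The absolute constant $B$ is chosen much larger than all of them. The letter $C$ denotes constants which may depend on the data of the theorem and on $B$, but not on $\nu$. Finally, $\nu$ is taken sufficiently large.

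Tangent planes at nearby points are identified by parallel transport. Thus the derivatives along a chain can be multiplied. Their products have determinant one, so each has the same norm as its inverse. We also fix a finite Darboux atlas. Using a chart instead of parallel transport changes the identification by at most $C$ times the distance.

The following estimate is used throughout.

\begin{fact}\label{linear}
Let $g,g'$ be area-preserving, within $C^2$-distance $1$ of $f$ and within $C^1$-distance $\varepsilon\le N^{-c}$ of each other. Let $(x_i)$ and $(y_i)$ be $\varepsilon$-chains for $g$ and $g'$, of the same length at most $N$, which are $\varepsilon$-close at some time. Suppose that all products of consecutive derivatives along $(x_i)$ have norm at most $N^4$. Then $d(x_i,y_i)\le N^c\varepsilon$ for all $i$, and corresponding products of derivatives differ by at most $N^c\varepsilon$.
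\end{fact}

\begin{proof}
The vectors $w_i=\exp_{x_i}^{-1}y_i$ satisfy $w_{i+1}=Dg(x_i)w_i+O(\varepsilon+|w_i|^2)$. Variation of constants and induction, in both directions of time, give the first bound. The individual derivatives then differ by $N^c\varepsilon$, and the same argument applies to their products.
\end{proof}

\subsection{Step 1: short periodic orbits}

A pair $(x,q)$ is \emph{tame} for $g$ if $1\le q\le N$ and $\|Dg^i(x)\|\le N$ for $0\le i\le q$.

\begin{proposition}\label{KS}
There are an absolute constant $a_0$ and a smooth map $g$, Hamiltonian isotopic to $f$ and with $d_{C^2}(f,g)\le1/N$, such that every tame pair with $d(g^qx,x)\le N^{-a_0}$ satisfies $|\tr Dg^q(x)-2|\ge N^{-a_0}$.
\end{proposition}

We first treat the pairs which have no earlier close return. Let
$$\Theta=\{2\cos(2\pi i/n): i\in\Z,\ 1\le n\le N\}.$$

\begin{lemma}\label{random}
For each $a\ge1$ there is $a'>a$, depending only on $a$, with the following property. Put $s=N^{-a}$ and $\kappa=N^{-a'}$. Let $g$ be smooth and area-preserving, with $d_{C^2}(f,g)\le1/2$. Then there is $g'$, Hamiltonian isotopic to $g$ and with $d_{C^2}(g,g')\le s$, such that every area-preserving $h$ with $d_{C^2}(h,g')\le\kappa$ satisfies: if $(x,q)$ is tame for $h$,
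$$d(h^ix,x)\ge s\ \text{ for } 0<i<q,\qquad\text{and}\qquad d(h^qx,x)\le\kappa,$$
then $\tr Dh^q(x)$ is at distance more than $\kappa$ from $\Theta$.
\end{lemma}

\begin{proof}
Cover $S$ by at most $Cs^{-2}$ balls $U_b$ of radius $s/100$. For $(t_1,t_2,v)\in[-\eta,\eta]^2\times[-\eta,\eta]^2$, let $\varphi_b$ be a Hamiltonian diffeomorphism supported in $4U_b$ which, in a centered Darboux chart, is equal on $2U_b$ to
$$z\mapsto M(t)z+v,\qquad M(t)=\begin{pmatrix}1&t_1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\t_2&1\end{pmatrix}.$$
It is obtained by cutting off linear and quadratic Hamiltonians, and it is $\eta s^{-c}$-close to the identity in $C^2$. Choose the parameters of all the balls uniformly and independently. Let $g'$ be $g$ followed by all the $\varphi_b$, in a fixed order. We take $\eta=(s/N)^{c}$ so small that $d_{C^2}(g,g')\le sN^{-c}$.

Suppose that the conclusion fails for some $h$, and fix a $\kappa$-dense set with at most $C\kappa^{-2}$ points. By Fact \ref{linear}, there are $x$ in this set, $q\le N$ and $\theta\in\Theta$ such that
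\begin{gather}
\|Dg^i(x)\|\le2N\ \ (0\le i\le q),\qquad d(g^ix,x)\ge s/2\ \ (0<i<q),\label{det}\\
d(g'^qx,x)\le N^c\kappa,\qquad |\tr Dg'^q(x)-\theta|\le N^c\kappa.\label{event}
\end{gather}
Condition (\ref{det}) is not random. We fix $(x,q,\theta)$ satisfying it, and bound the probability of (\ref{event}).

Choose $U_b\ni x$ and condition on the parameters of all other balls. By (\ref{det}), the orbit of $x$ can be affected by $\varphi_b$ only in its last step. So near $x$ we have $g'^q=\Psi_2\circ\varphi_b\circ\Psi_1$, where $\Psi_1,\Psi_2$ are now fixed. The first inequality in (\ref{event}) puts $\varphi_b(\Psi_1x)$ within $N^c\kappa$ of $z=\Psi_2^{-1}x$, and forces $\Psi_1x\in2U_b$. For each $t$, this has probability at most $N^c(\kappa/\eta)^2$ in $v$.

When it holds, the second inequality gives $|\tr(M(t)T)-\theta|\le N^c\kappa$, where $T=D\Psi_1(x)D\Psi_2(z)$ is a fixed matrix of determinant one and norm at most $N^c$. Now
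$$\tr(M(t)T)=\tr T+t_2T_{12}+t_1(t_2T_{11}+T_{21}),\qquad |T_{11}|+|T_{21}|\ge N^{-c}.$$
The coefficient of $t_1$ has modulus less than $\sqrt\kappa$ with probability at most $N^c\sqrt\kappa/\eta$. Otherwise $t_1$ is confined to an interval of length $N^c\sqrt\kappa$.

Hence (\ref{event}) has probability at most $N^c\eta^{-3}\kappa^{5/2}$. There are at most $CN^3\kappa^{-2}$ triples $(x,q,\theta)$, so the total probability is less than one if $a'$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{KS}]
Let $s_1=N^{-a_1}$, with $a_1$ a large absolute constant. Apply Lemma \ref{random} to $f$ with $s=s_1^2$, obtaining a margin $\kappa_1$. Put $s_2=\kappa_1^{10}$ and $s_3=s_2^2$. Apply the lemma to the resulting map with $s=s_3^2$, obtaining a map $g$ and a margin $\kappa_3$. Put $s_4=\kappa_3^{10}$, $s_5=s_4^2$ and $N^{-a_0}=s_5^2$. The map $g$ satisfies the conclusions of both applications.

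Let $(x,q)$ be tame, with $d(g^qx,x)\le s_5^2$. Regard $x_t=g^tx$, $0\le t<q$, as a cycle indexed by $\Z/q\Z$, and put $\Delta(i)=\max_t d(x_{t+i},x_t)$. This function is subadditive. By Fact \ref{linear},
\begin{equation}\label{Delta}
\Delta(i)\le N^c\big(d(x_i,x_0)+s_5^2\big).
\end{equation}
For $1\le j\le5$, the set $\{i:\Delta(i)\le s_j\}$ generates a subgroup $q_j\Z/q\Z$, on which $\Delta\le Ns_j$. Here $q_1|q_2|\cdots|q_5|q$. Work in one Darboux chart at $x$, and put $T_j=Dg^{q_j}(x)$. By Fact \ref{linear} and variation of constants,
\begin{equation}\label{powers}
Dg^{lq_j}(x)=T_j^l+O(N^cs_j)\qquad(0\le lq_j\le q).
\end{equation}

\emph{We claim that $q_1=q_2$ or $q_3=q_4$.} Suppose that $q_j\ne q_{j+1}$, where $j\in\{1,3\}$. Then $\Delta(q_j)>s_{j+1}$, so $v=x_{q_j}-x_0$ satisfies $N^{-c}s_{j+1}\le|v|\le Ns_j$. Let $n=q_{j+2}/q_j$, and add the relations
$$x_{(l+1)q_j}-x_{lq_j}=Dg^{lq_j}(x)v+O\big(N^c(|v|^2+s_5^2)\big),\qquad 0\le l<n.$$
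Using (\ref{powers}) for $T_1$, and $s_{j+2}=s_{j+1}^2$, we get
$$\Big|\sum_{l<n}T_1^{lq_j/q_1}v\Big|\le N^c(s_1|v|+s_{j+2})\le N^cs_1|v|.$$
The matrix on the left has norm at most $N^c$, so its determinant has modulus at most $N^cs_1$. Hence $T_1^{q_j/q_1}$ has an eigenvalue $\mu$ with $|\sum_{l<n}\mu^l|\le N^c\sqrt{s_1}$. As $n\le N$ and $a_1$ is large, this implies
$$|\mu-1|\ge\frac1{4N}\qquad\text{and}\qquad|\mu^n-1|\le N^{-2}.$$
For $j=1$, the second inequality puts both eigenvalues of $T_1^{q_3/q_1}$ within $2N^{-2}$ of $1$, since their product is $1$. This is incompatible with the first inequality for $j=3$. The claim follows.

Choose $j\in\{1,3\}$ with $q_j=q_{j+1}$. By (\ref{Delta}), $d(g^ix,x)\ge s_j^2$ for $0<i<q_j$, while $d(g^{q_j}x,x)\le2Ns_{j+1}$. So $\tr T_j$ is at distance at least $\kappa_j/2$ from $\Theta$.

Let $\lambda$ be an eigenvalue of $T_j$ with $|\lambda|\le1$, and let $n=q/q_j$. If $|\lambda^n-1|\le1/4$, then $\lambda$ is within $2|\lambda^n-1|$ of an $n$-th root of unity, and $\tr T_j$ is within $6|\lambda^n-1|$ of $\Theta$. Therefore, in all cases,
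$$|\tr T_j^n-2|=|\lambda|^{-n}|\lambda^n-1|^2\ge\kappa_j^2/144 .$$
Since $T_j=T_{j+1}$, (\ref{powers}) gives $Dg^q(x)=T_j^n+O(N^c\kappa_j^{10})$. This proves the proposition.
\end{proof}

From now on $g$ is this map, and all chains are chains for $g$. Let $\PP$ be the union of the periodic orbits whose least period $q$ is at most $K$ and along which $\|Dg^i\|\le\sqrt N$ for $0\le i\le q$.

\begin{lemma}\label{per}
\begin{itemize}
\item[(1)] If $1\le q\le K$, $\|Dg^i(x)\|\le5K^2$ for $0\le i\le q$, and $d(g^qx,x)\le\varepsilon\le N^{-c}$, then $d(x,\PP)\le N^c\varepsilon$.
\item[(2)] Distinct points of $\PP$ are at distance at least $N^{-c}$.
\item[(3)] If $p\in\PP$ has least period $q$, a linear change of coordinates with distortion at most $N^c$ turns $Dg^q(p)$ into a rotation, or into $\mathrm{diag}(\lambda,\lambda^{-1})$ with $1+N^{-c}\le|\lambda|\le N$.
\end{itemize}
\end{lemma}

\begin{proof}
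For a tame pair as in Proposition \ref{KS}, we have $\det(Dg^q-I)=2-\tr Dg^q$, so $\|(Dg^q(x)-I)^{-1}\|\le N^c$. Also, $Dg^q$ is $N^c$-Lipschitz on a ball of radius $N^{-c}$ around $x$. Let $d(g^qx,x)\le\varepsilon$, with $\varepsilon$ below a suitable $N^{-c}$. By the inverse function theorem, $g^q$ has a unique fixed point in a ball of radius $N^{-c}$ around $x$, and it lies within $N^c\varepsilon$ of $x$.

In (1), the derivatives along the orbit of this fixed point are at most $(6K^2)^3\le\sqrt N$ over one period, so it belongs to $\PP$.

For (2), let $p,p'\in\PP$ be closer than a suitable $N^{-c}$, with periods $q,q'$. Then $g^qp'$ is a fixed point of $g^{q'}$ near $p'$, so $g^qp'=p'$ by uniqueness. Uniqueness for $g^q$ now gives $p'=p$.

For (3), the pair $(p,2q)$ is tame, so $T=Dg^q(p)$ satisfies $|(\tr T)^2-4|=|\tr T^2-2|\ge N^{-a_0}$. Thus $T$ has norm at most $N$, and its eigenvalues are $N^{-c}$ apart.
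\end{proof}

\subsection{Step 2: a chain which avoids $\PP$}

The map $g$ is a perturbation in the sense of Theorem \ref{main}, and we may assume that it does not already satisfy the conclusion. In each case we choose an initial $\delta^2$-chain, and say which $\sqrt\delta$-chains are \emph{admissible}.

\begin{itemize}
\item[(a)] Fix disjoint closed disks in $U$ and $V$. By Lemma \ref{per}(2), they contain points $x$ and $y$ at distance at least $\sqrt\delta$ from $\PP$. Recurrent points are dense and $S$ is connected, so there is a $\delta^2$-chain from $x$ to $y$. The admissible chains are those from $x$ to $y$.

\item[(b)] A typical point of a suitable ergodic measure gives a $\delta^2$-cycle with $\sum_{k=1}^L\psi(x_k)>\epsilon L$. A cycle is admissible if $\sum_{k=1}^L\psi(x_k)>\sqrt\delta\,(L-\frac12)$. By assumption, $\psi$ has nonpositive average on every periodic orbit of $g$.

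\item[(c)] Choose a $\delta^2$-cycle with rotation vector outside $\Omega$, and an affine function $\ell$ which is positive at this vector and nonpositive on $\Omega$. A cycle is admissible if its \emph{gain} $L\,\ell(w/L)$ is positive. The gain is linear in $(w,L)$, and by assumption it is nonpositive on every periodic orbit of $g$.
\end{itemize}

Suppose that $d(x_k,x_l)\le\delta^{0.9}$, with $k<l$. In case (a), \emph{cutting} the chain means deleting $x_{k+1},\dots,x_l$. In the other cases, it means forming the two cycles $(x_{k+1},\dots,x_l)$ and $(x_{l+1},\dots,x_{k+L})$. All chains below have jumps much smaller than $\sqrt\delta$.

\begin{fact}\label{cut}
If an admissible cycle is cut, and at most $N$ points of each piece are then moved by at most $\delta^{0.9}$, then one of the two resulting cycles is admissible.
\end{fact}

\begin{proof}
In case (c) the two gains add up to the original one. In case (b) the two sums add up to the original one, up to $CN\delta^{0.9}$, while the two thresholds add up to the original threshold minus $\sqrt\delta/2$.
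\end{proof}

\begin{lemma}\label{avoid}
There is an admissible $2\delta$-chain of length at most $C\delta^{-2}$ which stays at distance at least $\delta^{0.9}$ from $\PP$.
\end{lemma}

\begin{proof}
Choose a point $p$ on each orbit in $\PP$. Let $q$ be its period and $T=Dg^q(p)$, and use coordinates centered at $p$ as in Lemma \ref{per}(3). A \emph{run} of the initial chain is a maximal sequence $z_i=x_{k+iq}$, $0\le i\le t$, of points with $|z_i|\le\delta^{0.6}$. Along a run,
\begin{equation}\label{run}
z_{i+1}=Tz_i+O(N^c\delta^{1.2}).
\end{equation}
During the interval $[k,k+tq]$ the chain follows the orbit of $p$ within $N^c\delta^{0.6}$. By Lemma \ref{per}(2), different runs have disjoint intervals.

No run of a cycle is infinite. Otherwise the cycle would have the rotation vector of $p$ in case (c), and almost the same average of $\psi$ in case (b). In case (a) the endpoints are far from $\PP$. So in all cases maximality gives $|z_0|,|z_t|\ge N^{-c}\delta^{0.6}$.

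Each time at which the chain is $\delta^{0.9}$-close to $\PP$ lies in the interval of a run with $|z_{i_0}|\le N^c\delta^{0.9}$ for some $i_0$. We replace every such run by a sequence $z_0=z'_0,\dots,z'_{t'}=z_t$ satisfying
\begin{equation}\label{newrun}
t'\le t,\qquad |z'_{i+1}-Tz'_i|\le N^c\delta^{1.05},\qquad \delta^{0.85}\le|z_i'|\le2\delta^{0.6}.
\end{equation}

\emph{$T$ is a rotation.} By (\ref{run}), $|z_i|$ changes by at most $N^c\delta^{1.2}$ at each step, so $t\ge N^{-c}\delta^{-0.6}$. Join $z_0$ to $T^{-t}z_t$ by a path $\gamma:[0,1]\to\R^2$ of speed at most $5\delta^{0.6}$, interpolating linearly in polar coordinates. Take $t'=t$ and $z_i'=T^i\gamma(i/t)$.

\emph{$T$ is diagonal.} Write $z_i=(\xi_i,\sigma_i)$. Summing the errors in (\ref{run}) gives
$$\xi_0=\lambda^{-i_0}\xi_{i_0}+O(N^c\delta^{1.2}),\qquad \sigma_{i_0}=\lambda^{-i_0}\sigma_0+O(N^c\delta^{1.2}).$$
The first relation gives $|\xi_0|\le N^c\delta^{0.9}$, hence $|\sigma_0|\ge N^{-c}\delta^{0.6}$. The second then gives $|\lambda|^{-i_0}\le N^c\delta^{0.3}$, and the first improves to $|\xi_0|\le N^c\delta^{1.2}$. In the same way,
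$$|\xi_t|\ge N^{-c}\delta^{0.6},\qquad|\lambda|^{i_0-t}\le N^c\delta^{0.3},\qquad|\sigma_t|\le N^c\delta^{1.2}.$$
Let $t'$ be the least integer with $|\lambda|^{-t'}\le\delta^{0.45}$. Then $t'\le t$. For $0<i<t'$, put $z_i'=(\lambda^{i-t'}\xi_t,\lambda^{-i}\sigma_0)$. The errors at the two ends are $O(\delta^{1.05})$ before applying $T$, and the product of the two coordinates has modulus at least $N^{-c}\delta^{1.65}$. This gives (\ref{newrun}).

After each $z_i'$ with $i<t'$, insert its first $q-1$ iterates. We obtain a $\delta$-chain at distance at least $\delta^{0.9}$ from $\PP$. In each run we have removed $t-t'\ge0$ turns around a periodic orbit. So in case (c) the gain has not decreased. In case (b) the sum of $\psi$ has decreased by at most $N^c\delta^{0.6}L$, where $L$ is the original length. The new chain is therefore admissible.

Finally, partition $S$ into at most $C\delta^{-2}$ cells of diameter at most $\delta$. Whenever two terms lie in the same cell, cut there and keep an admissible piece; in case (a), disregard the endpoints. Throughout this process, the image of each term stays within $\delta$ of the cell of the next term. The process ends with the required chain.
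\end{proof}

\subsection{Step 3: a cheap chain and its tangencies}

Let $r$ be defined by $\nu^r=\delta^{-3}$; it is an absolute constant. The \emph{cost} of a chain is $\sum_{k=1}^LE_k$, where
$$E_k=1+\Big(\frac{d(gx_{k-1},x_k)}{\delta}\Big)^r+\Big(\frac{\delta^{0.9}}{d(x_k,\PP)}\Big)^r .$$
The last term is omitted if $\PP$ is empty. Fix an admissible chain $(x_k)$ whose cost is within $1/4$ of the infimum. By Lemma \ref{avoid} its cost is at most $\delta^{-3}$, so
\begin{equation}\label{apriori}
d(gx_{k-1},x_k)\le\nu\delta,\qquad d(x_k,\PP)\ge\delta^{0.9}/\nu .
\end{equation}

Let $A(k,l):T_{x_k}S\to T_{x_l}S$ be the product of the derivatives along the chain, with $A(l,k)=A(k,l)^{-1}$. The \emph{window} $W_k$ is the largest interval of times $l$ containing $k$ on which
$$|l-k|\le K\qquad\text{and}\qquad\|A(k,l)\|\le K.$$
In case (a), $k$ is \emph{interior} if $W_k$ contains neither $0$ nor $L$. In a cycle every time is interior. On each side of an interior time, the window either has $K$ steps or ends with a norm at least $K/C$.

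\begin{fact}\label{return}
\begin{itemize}
\item[(1)] If $0<|l-k|\le K$ and $\|A(k,i)\|\le2K$ for all $i$ from $k$ to $l$, then $d(x_k,x_l)>\delta^{0.95}$.
\item[(2)] Let $k_1<\dots<k_n$ be times at which the chain lies in one ball of radius $N^c\delta$. Then $k_2,\dots,k_{n-1}$ are interior. Let $k_*$ be one of these, and put $W=W_{k_*}-k_*$. For $1<i<n$, the interval $k_i+W$ lies strictly between $k_{i-1}$ and $k_{i+1}$, and
$$A(k_i+j,k_i+j')=A(k_*+j,k_*+j')+O(N^c\delta)\qquad(j,j'\in W).$$
\end{itemize}
\end{fact}

\begin{proof}
If (1) failed, Fact \ref{linear} and Lemma \ref{per}(1) would put the earlier point within $N^c\delta^{0.95}$ of $\PP$, contradicting (\ref{apriori}).

By (1), $W_{k_i}$ contains no other $k_{i'}$, so the middle times are interior. Fact \ref{linear} gives the comparison of derivatives as long as $k_i+j$ is a time of the chain. In particular $\|A(k_i,k_i+j)\|\le2K$ there. By (1) again, $k_i+W$ cannot reach $k_{i\pm1}$.
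\end{proof}

An interior time $k$ is \emph{thin} if there is a unit vector $u\in T_{x_k}S$ with
$$\sum_{l\in W_k}|A(k,l)u|\le\nu^4,$$
and we then fix such a vector $u^k$. The other interior times are \emph{thick}. The next lemma says that the chain is easy to steer at thick times, and that thin times are approximate tangencies.

\begin{lemma}\label{thin}
\begin{itemize}
\item[(1)] If $k$ is thick, every $v\in T_{x_k}S$ can be written as $v=\sum_{l\in W_k}A(l,k)e_l$, with $|e_l|\le\nu^{-4}|v|$.
\item[(2)] If $k$ is thin, there is an interval $I_k=[k^-,k^+]\subset W_k$ with $k^-<k<k^+$ and $|k^\pm-k|\le\nu^{26}$, such that
$$|A(k,k^\pm)u^k|\le\nu^{-22},\qquad \|A(k,l)\|\le\nu^{75}\quad(l\in I_k).$$
\item[(3)] Each time belongs to at most $2\nu^8$ of the intervals $I_k$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The sums $\sum A(l,k)e_l$ with $|e_l|\le1$ form a compact convex set. Preservation of area gives $\omega(u,A(l,k)e)=\omega(A(k,l)u,e)$. So the maximum of $\omega(u,\cdot)$ on this set is $\sum_l|A(k,l)u|$, which exceeds $\nu^4$ for every unit vector $u$. The set therefore contains the disk of radius $\nu^4$.

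(2) Put $u_l=A(k,l)u^k$, and let $\perp$ denote rotation by a right angle. As determinants are one,
$$A(k,l)u_k^\perp=\beta_lu_l+\frac{u_l^\perp}{|u_l|^2},\qquad\beta_k=0,\qquad|\beta_{l\pm1}-\beta_l|\le\frac{C}{|u_l|^2}.$$
At most $\nu^{26}$ times of $W_k$ have $|u_l|>\nu^{-22}$. Move away from $k$ in either direction, until this inequality first fails or the window ends. Up to that time $|\beta_l|\le C\nu^{70}$ and $|u_l|\le\nu^4$, so $\|A(k,l)\|\le\nu^{75}$. Both the number of steps and the norm are much smaller than $K$. So the window has not ended, and we have found $k^\pm$.

(3) Fix $l$, and let $I$ be the union of the intervals $I_k$ which contain it. For each of these $k$ we have $\|A(k,i)\|\le\nu^{225}$ on $I$, so $I\subset W_k$. On $T_{x_l}S$, consider the quadratic forms
$$Q_i(v)=|A(l,i)v|^2,\qquad Q=\sum_{i\in I}Q_i .$$
The traces of the $Q_i$ with respect to $Q$ add up to $2$. For each of our $k$, the vector $v=A(k,l)u^k$ has $Q_k(v)=1$ and $Q(v)\le\nu^8$. So the trace of $Q_k$ is at least $\nu^{-8}$.
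\end{proof}

Suppose that each $x_l$ is replaced by $\exp_{x_l}w_l$, where $|w_l|\le N^c\delta$. Then the jump at time $l$ changes by at most
\begin{equation}\label{defect}
|w_l-A(l-1,l)w_{l-1}|+N^c\delta^2 .
\end{equation}
Assign a number $\zeta_k\in[0,1]$ to each thin time, periodically in the case of a cycle. Define the \emph{slide}
$$y_l(\zeta)=\exp_{x_l}w_l,\qquad w_l=\nu^{11}\delta\sum_{k:\ k^-\le l<k^+}\zeta_k\,A(k,l)u^k .$$
Each summand contributes to the first term of (\ref{defect}) only at $k^-$ and $k^+$, and there by at most $\nu^{-11}\delta$. By Lemma \ref{thin}(3),
\begin{equation}\label{slide}
|w_l|\le2\nu^{23}\delta,\qquad\text{and each jump changes by at most }\nu^{-2}\delta .
\end{equation}

\subsection{Step 4: separating the passages}

We say that the time $k$ \emph{can reach} a set if $y_k(\zeta)$ belongs to it for some $\zeta$.

\begin{lemma}\label{crowd}
There is an absolute constant $m_1$ such that:
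\begin{itemize}
\item[(1)] at most $m_1$ times can reach a given ball of radius $\nu^{-2}\delta$;
\item[(2)] at most $m_1$ thick times can reach a given ball of radius $2\nu^2\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
In either case, list the times in question in increasing order. By (\ref{slide}), Fact \ref{return}(2) applies to them. Discard the first and the last, and choose $k_*$ and $W$ as in that fact. Write $A_*(i,j)=A(k_*+i,k_*+j)$.

Give each remaining time $k$ the weight $\sum_{l\in k+W}E_l$, which lies in $[1,\nu^r]$. If more than $3(r+1)$ times remain, then four of them have weights within a factor $\nu$ of one another. Call them $k_1<k_2<k_3<k_4$, and call their weights $\Gamma_1,\dots,\Gamma_4$. We will make a shortcut from $k_1$ to $k_3$ which lowers the cost.

Choose a slide $y$ such that $y_{k_1}$ lies in the ball. We may set $\zeta_k=0$ whenever $k_1\notin I_k$ (modulo $L$ for a cycle), because this does not change $y_{k_1}$. On the remaining intervals, $\|A(k_1,\cdot)\|\le\nu^{150}$ and the distance to $k_1$ is at most $2\nu^{26}$. So these intervals lie in $k_1+W$. In the same way, choose a slide $y'$ which acts only in $k_3+W$, such that $y'_{k_3}$ lies in the ball.

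Let $v$ be the vector from $y_{k_1}$ to $y'_{k_3}$, transported to $x_{k_*}$. We can write
$$v=\sum_{i\in W}A_*(i,0)e_i,\qquad|e_i|\le4\nu^{-2}\delta .$$
In case (1), take $e_0=v$ and all other $e_i=0$. In case (2), use Lemma \ref{thin}(1). Now, for $j\in W$, move
$$y_{k_1+j}\ \text{ by }\sum_{i\le j}A_*(i,j)e_i\quad(j\le0),\qquad\quad y'_{k_3+j}\ \text{ by }-\sum_{i>j}A_*(i,j)e_i\quad(j\ge0).$$
The two points obtained for $j=0$ agree up to $N^c\delta^2$. Form the chain which follows the first sequence up to time $k_1$, and then the second one from time $k_3+1$ on.

We compare its cost with that of $(x_k)$. The terms with $k_1<l\le k_3$ have disappeared. They include the interval $k_2+W$, so this saves at least $\Gamma_2$. The other terms have changed only in $k_1+W$ and $k_3+W$. There the points have moved by at most $N^c\delta$. By (\ref{defect}), (\ref{slide}) and Fact \ref{return}(2), the jumps have changed by at most $6\nu^{-2}\delta$. In view of (\ref{apriori}), each such $E_l$ is multiplied by at most $1+C\nu^{-2}$. So the cost has dropped by at least
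$$\Gamma_2-C\nu^{-2}(\Gamma_1+\Gamma_3)\ge(1-C\nu^{-1})\Gamma_2\ge\tfrac12 .$$

In case (a) the endpoints have not moved, so the new chain is admissible. This contradicts the choice of $(x_k)$. For a cycle, we also make the same construction from $k_3$ to $k_1+L$, where the saving comes from $\Gamma_4$. Both resulting cycles are cheaper by at least $1/2$, and one of them is admissible by Fact \ref{cut}. This is again a contradiction. So $m_1=3r+5$ works.
\end{proof}

\begin{lemma}\label{sparse}
There are an absolute constant $m$ and a choice of $\zeta$ such that every closed ball of radius $\nu^2\delta$ contains $y_k(\zeta)$ for at most $m$ times $k$.
\end{lemma}

\begin{proof}
Choose the $\zeta_k$ uniformly and independently, and let $G$ be a ball of radius $2\nu^2\delta$. It is covered by $C\nu^8$ balls of radius $\nu^{-2}\delta$. By Lemma \ref{crowd}(1), at most $C\nu^8$ times can reach $G$. At most $m_1$ of them are thick, and by Fact \ref{return}(2) at most two are not interior. Let $J$ be the set of the thin ones.

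By Fact \ref{return}(1), no interval $I_k$ with $k\in J$ contains another time of $J$. Condition on all the $\zeta_k$ with $k\notin J$. Then, for $k\in J$, the point $y_k$ depends only on $\zeta_k$. The vector $w_k$ is uniformly distributed on a segment of length $\nu^{11}\delta$. So the events $y_k\in G$, $k\in J$, are independent, and each has probability at most $C\nu^{-9}$.

The probability that at least $2r$ of them occur is at most
$$(C\nu^8\cdot C\nu^{-9})^{2r}\le\nu^{-r}=\delta^3 .$$
There is a family of at most $C\delta^{-2}$ balls $G$ such that each closed ball of radius $\nu^2\delta$ lies in one of them. A union bound gives the lemma, with $m=m_1+2r+2$.
\end{proof}

\subsection{Step 5: the perturbation}

Let $(y_k)$ be the chain of Lemma \ref{sparse}. By (\ref{apriori}) and (\ref{slide}), it is a $2\nu\delta$-chain. It goes from $x$ to $y$ in case (a), it has $\sum\psi(y_k)>0$ in case (b), and it has positive gain in case (c).

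Put $b=(\nu/2)^{1/m}$, and consider the $m+1$ radii $2\nu\delta\,b^i$, $0\le i\le m$. The largest one is $\nu^2\delta$. For a point $z$ of the chain, each closed ball around $z$ with one of these radii contains between $1$ and $m$ terms. So one of the radii, say $R(z)$, is such that the closed balls of radii $R(z)$ and $bR(z)$ contain the same terms.

Go through the points in order of decreasing $R(z)$. Whenever $z$ does not yet belong to a cluster, declare it a center, and let its \emph{cluster} consist of the terms within $R(z)$ of it. A later center is at distance more than $bR(z)$ from $z$. Hence the balls of radius $bR(z)/2$ around the centers are pairwise disjoint, and the clusters partition the terms.

Whenever two terms lie in the same cluster, cut there. For a cycle, keep a piece with positive sum of $\psi$, or with positive gain; such a piece exists because no point is moved. We end with a chain $(y_k)$ which visits each cluster at most once, and in which $g(y_{k-1})$ is within $2\nu\delta$ of the cluster of $y_k$. In case (a), it starts at $x$ and ends within $2\nu^2\delta$ of $y$, hence in $V$.

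If $z$ is the center of the cluster of $y_k$, then $g(y_{k-1})$ and $y_k$ both lie within $2R(z)$ of $z$. In a Darboux chart, cut off at scale $bR(z)$ the linear Hamiltonian of the translation taking the first point to the second. We get a Hamiltonian diffeomorphism, supported in the ball of radius $bR(z)/2$ around $z$, which takes $g(y_{k-1})$ to $y_k$. Its distance to the identity is at most $C/b$ in $C^1$, and at most $C/\delta$ in $C^2$.

Let $\varphi$ be the composition of these maps, and put $h=\varphi\circ g$. The supports are disjoint, so $h(y_{k-1})=y_k$ for all $k$. Thus $h$ has the orbit required in (a), (b) or (c). Disjointness also gives the same two bounds for $\varphi$. By interpolation,
$$d_{C^{1+\alpha}}(h,g)\le C\,b^{-(1-\alpha)}\delta^{-\alpha}\le C\,\nu^{-(1-\alpha)/m+\alpha r/3}.$$
Take $\alpha=1/(mr)$, which is an absolute constant. Then the exponent is negative. Since $d_{C^2}(f,g)\le1/N$, the map $h$ belongs to $\UU$ for large $\nu$. This proves Theorem \ref{main}. \qed

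\section{Proofs of the generic statements}

A periodic orbit of least period $q$ is nondegenerate if $\tr Dg^q\ne2$ along it. Such an orbit persists under $C^1$-small perturbations. Any periodic orbit of a smooth map can be made nondegenerate, without moving it, by a $C^\infty$-small Hamiltonian perturbation: use the matrices $M(t)$ from Lemma \ref{random}.

\subsection{Proof of Theorem \ref{generic}}

For $U,V$ in a countable base of $S$, the set of maps for which some positive iterate of $U$ meets $V$ is open in $\DD$. It is dense by Theorem \ref{main}(a). So a generic map is transitive.

Let $\psi$ range over a countable set of Lipschitz functions which is dense in $C^0(S)$. Let $M_\psi(f)$ be the maximum of $\int\psi\,d\mu$ over the invariant probabilities of $f$. Let $P_\psi(f)\in[-\infty,\infty)$ be the supremum of the averages of $\psi$ on its nondegenerate periodic orbits. The first function is upper semicontinuous and the second is lower semicontinuous. Hence a generic $f$ is a continuity point of all of them.

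Suppose that $P_\psi(f)<a<a+\epsilon<M_\psi(f)$ for such an $f$. These inequalities then hold on a neighborhood of $f$. Apply Theorem \ref{main}(b) to $\psi-a$ and to an element of $\DD^\infty$ in this neighborhood. We obtain a map in the neighborhood with a periodic orbit of average greater than $a$. Making the orbit nondegenerate gives a contradiction. Therefore $P_\psi(f)=M_\psi(f)$ for all $\psi$.

By the Hahn--Banach theorem, the closed convex hull of the periodic measures of $f$ is the set of all its invariant probabilities. By Milman's converse to the Krein--Milman theorem, the extreme points of this set lie in the closure of the periodic measures. These extreme points are the ergodic measures. \qed

\subsection{Proof of Theorem \ref{rotation}}

We work in the open subset of $\DD$ formed by the maps homotopic to the identity. Fix a countable base $(\UU_i)$ of small open sets, with a continuous choice of lifts on each.

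\medskip\noindent\emph{The interior.} Let $v\in\Z^2\setminus\{0\}$ and $f\in\DD^\infty$, and put
$$\Omega=\{z:\langle z-\rho_\Leb(\widetilde f),v\rangle\le0\}.$$
A Hamiltonian perturbation $g$ of $f$ has $\rho_\Leb(\widetilde g)=\rho_\Leb(\widetilde f)$. By Theorem A and (\ref{pseudo}), applied to $\widetilde g+tv$ with small $t>0$, the set $\rho_\delta(\widetilde g)$ contains $\rho_\Leb(\widetilde f)+tv\notin\Omega$. So Theorem \ref{main}(c) applies. It follows that an open and dense set of maps have a nondegenerate periodic orbit whose rotation vector $z$ satisfies $\langle z-\rho_\Leb,v\rangle>0$.

A generic $f$ has such orbits for all $v$. Their rotation vectors are rational, and for no $v$ is $\langle\cdot,v\rangle$ constant on them. Hence they are not collinear, and $\rho(\widetilde f)$ has interior. By Theorem C, $\rho_\Leb(\widetilde f)$ is an interior point.

\medskip\noindent\emph{The dichotomy.} Let $\Omega_i$ be the closed convex hull of the rotation vectors of all periodic orbits of all maps in $\UU_i\cap\DD^\infty$. The set
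$$\mathcal O_i=\{g\in\UU_i:\ \rho_\delta(\widetilde g)\subset\Omega_i\text{ for some }\delta>0\}$$
is open, since a $\delta/2$-cycle of a nearby map is a $\delta$-cycle of $g$. It is dense in $\UU_i$. Otherwise Theorem \ref{main}(c) would give a map in $\UU_i\cap\DD^\infty$ with a periodic orbit whose rotation vector is outside $\Omega_i$.

The set $\mathcal F_i=\{g\in\UU_i:\Omega_i\subset\rho(\widetilde g)\}$ is closed in $\UU_i$ by Theorem A, so its boundary in $\UU_i$ is nowhere dense. Thus a generic $f$ belongs to $\mathcal O_i\setminus\partial\mathcal F_i$ for every $i$ such that $f\in\UU_i$.

Suppose that (ii) fails for such an $f$. Then $\Omega_i\subset\rho(\widetilde f)$ for some $\UU_i$ containing $f$. Since $f\in\mathcal O_i$, there is $\delta>0$ with
$$\rho(\widetilde f)\subset\rho_\delta(\widetilde f)\subset\Omega_i\subset\rho(\widetilde f).$$
By (\ref{pseudo}), $\rho(\widetilde h)\subset\rho(\widetilde f)$ for every homeomorphism $h$ which is $C^0$-close to $f$. By Theorem B, $\rho(\widetilde f)$ is a polygon with rational vertices. Finally, $f$ belongs to $\mathcal F_i$ and not to its boundary. So $\rho(\widetilde g)\supset\Omega_i=\rho(\widetilde f)$ for all $g\in\DD$ near $f$, and the rotation set is locally constant. This is (i). Clearly (i) and (ii) exclude each other. \qed

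\end{document}
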